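\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.3in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setenumerate{label=(\roman*),topsep=1pt,itemsep=1pt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\IA}{\mathbb{A}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sT}{\mathcal{T}}
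\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\hw}{\mathrm{hw}}
\newcommand{\Cok}{\mathrm{Cok}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\THH}{\mathrm{THH}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\trf}{trf}
\DeclareMathOperator{\maps}{Map}
\DeclareMathOperator*{\holim}{holim}

\begin{document}

\title{Untwisting nearby Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a closed exact Lagrangian in the cotangent bundle of a closed $n$-manifold $Q$. Over the sphere spectrum, $L$ is known to be equivalent to the zero section up to a twist in $[Q,B(G/O)]$. Working with generating functions, we prove that the twist vanishes at the prime $2$ and at every prime satisfying the Kummer--Vandiver conjecture. This is optimal: the twist, or the stable Gauss map, vanishes for all nearby Lagrangians if and only if that conjecture is true. Unconditionally, we show that $L\to Q$ has trivial normal invariant, and that it is homotopic to a diffeomorphism when $Q$ is simply connected, $n\geq 5$ and $n\not\equiv 1 \bmod 4$. To this end we determine the primes at which the Hatcher--Waldhausen map is split injective.
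\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Statement of results}

Let $Q$ be a closed connected $n$-manifold and let $L\subset T^*Q$ be a \emph{nearby Lagrangian}, that is, a closed connected exact Lagrangian submanifold. The projection $\pi\colon L\to Q$ is a simple homotopy equivalence \cite{Abo1,Kra1,AK}. Asplund--Deshmukh--Pieloch \cite{ADP} proved that in the Donaldson--Fukaya category over a commutative ring spectrum, every brane on $L$ is isomorphic to \emph{some} brane on the zero section. Porcelli--Smith \cite{PS} extended this to quasi-isomorphic Lagrangians in Liouville domains. Over the sphere spectrum $\IS$, a brane structure consists of a grading and a lift of the stable Gauss map $L\to U/O$ to $B(G/O)$, where $G=\GL_1(\IS)$. These theorems therefore identify $L$ with $Q$ up to a twist with values in $B(G/O)$, which they leave undetermined.

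Our first goal is to determine the twist. We use its generating function model \cite{ACGK,AACK}.

\begin{defn}[Definition~\ref{dfn:twist}]
The fiberwise Morse homotopy type of a twisted generating function of tube type for $L$ is, locally over $Q$, a family of spheres. The local families differ by vector bundles, so they define a class in $[Q,B(G/O)]$ lifting the stable Gauss map. We call it a \emph{twist} of $L$.
\end{defn}

Call a prime $p$ \emph{exceptional} if it divides the class number of $\IQ(\zeta_p+\zeta_p^{-1})$. The Kummer--Vandiver conjecture asserts that there are no exceptional primes. There are none below $2^{31}$ \cite{HHO}. Our main theorem is the following.

\begin{thm}[Section~\ref{sec:twist}]\label{thm:main}
Any twist of a nearby Lagrangian $L\subset T^*Q$ has finite order. If a prime $p$ divides this order, then $p$ is exceptional and $H^*(Q;\IZ)$ has $p$-torsion.

Suppose that $H^*(Q;\IZ)$ has no torsion at exceptional primes. Then the stable Gauss map of $L$ is null-homotopic, and $L$ has an untwisted generating function of tube type whose family of spheres is stably trivial.
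\end{thm}

No exceptional prime can be removed from this statement.

\begin{thm}[Section~\ref{sec:sharp}]\label{thm:sharp}
If $p$ is exceptional, then there is a nearby Lagrangian whose stable Gauss map is essential at $p$. Hence the following are equivalent:
\begin{enumerate}
\item Every twist of every nearby Lagrangian is zero.
\item The stable Gauss map of every nearby Lagrangian is null-homotopic.
\item The Kummer--Vandiver conjecture is true.
\end{enumerate}
\end{thm}

\begin{rem}
It was known that the stable Gauss map vanishes on homotopy groups \cite{ACGK}, and that it becomes null-homotopic after applying the $J$-homomorphism \cite{Jin,ACGK}. We expect the twist above to agree with the Floer-theoretic one of \cite{ADP,PS}. We do not prove this comparison, and none of our results uses it.
\end{rem}

\subsection{The smooth topology of nearby Lagrangians}

Our second goal is to identify $L$ as a smooth manifold. Here no arithmetic hypothesis is needed.

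\begin{thm}[Sections~\ref{sec:twist} and~\ref{sec:signature}]\label{thm:smooth}
Let $L\subset T^*Q$ be a nearby Lagrangian.
\begin{enumerate}
\item The normal invariant of $\pi$ in $[Q,G/O]$ is trivial. In particular $TL$ is stably isomorphic to $\pi^*TQ$, and $L\times S^2$ is diffeomorphic to $Q\times S^2$ if $n\geq3$.
\item If $Q$ is simply connected, $n\geq5$ and $n\not\equiv1\bmod4$, then $\pi$ is homotopic to a diffeomorphism.
\item If $Q$ is simply connected, $n\geq5$ and $n\equiv1\bmod4$, then $\pi$ is homotopic to a homeomorphism, and $L$ is diffeomorphic to $Q$ or to the connected sum of $Q$ with the Kervaire sphere.
\end{enumerate}
\end{thm}

\begin{cor}
Two homotopy spheres of dimension $n\geq5$, $n\not\equiv1\bmod4$, have symplectomorphic cotangent bundles if and only if they are diffeomorphic. In particular no exotic $7$-sphere is Lagrangian in $T^*S^7$. \qed
\end{cor}

\begin{rem}
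The normal invariant was known to be $2$-torsion, by Abouzaid--\'Alvarez-Gavela--Courte--Kragh \cite{AACK}, and to be a multiple of the Hopf map, by Porcelli--Smith \cite{PS}. For homotopy spheres see also \cite{Abo2,EKS,AG}. Those results do not constrain spheres that bound parallelizable manifolds. One cannot conclude in general that $L$ is Hamiltonian isotopic to $Q$, by the counterexample in \cite{OAI}.

Theorem~\ref{thm:smooth} falls short of proving that $\pi$ is always homotopic to a diffeomorphism when $n\geq5$. We do not exclude the Kervaire sphere, and we do not determine the surgery obstruction when $\pi_1Q\neq1$.
\end{rem}

\subsection{Sketch of the proof of the main theorem}

Let $\Wh$ be the cofiber of the unit $\IS\to K(\IS)$, and let $\sH=\varOmega^{\infty+1}\Wh$ be the stable $h$-cobordism space of a point. A twist of $L$ lifts to the total space of a fibration $\sH\to\sF\to B(G/O)$, whose connecting map is the Hatcher--Waldhausen map $\hw\colon G/O\to\sH$. Kragh \cite{Kra2} and Abouzaid--Courte--Guillermou--Kragh \cite{ACGK} used that $\hw$ is a rational equivalence \cite{Bok}. We deduce Theorem~\ref{thm:main} from an integral statement.

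\begin{thm}[Section~\ref{sec:bso}]\label{thm:hw}
The $p$-completion of $\hw\colon G/O\to\sH$ has a left homotopy inverse if and only if $p$ is not exceptional. In particular it has one at $p=2$.
\end{thm}

At each prime, $G/O$ is the product of $BSO$ and the cokernel-of-$J$ space. We split off the latter using the cyclotomic trace. Tested on classifying spaces of finite $p$-groups, the trace becomes an explicit logarithm on Burnside rings, and this logarithm is triangular. The factor $BSO$ only needs to be detected in degrees at most $2p-2$. For $p=2$ this is done by a map of Rognes \cite{Rog}. For odd $p$ it comes down to the Reidemeister torsion of lens spaces, which is how cyclotomic units enter.

In dimension $4k-1$, Theorem~\ref{thm:smooth}(ii) needs one more idea. Since $L$ is embedded, its difference function has no nonzero critical value. We show that this forces the signature of a normal cobordism from $L$ to $Q$ to vanish.

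\subsection{Outline}

Section~\ref{sec:tubes} recalls the results on tubes that we use. In Section~\ref{sec:trace} we compute the trace of a unit. Sections~\ref{sec:cok} and~\ref{sec:bso} treat the two factors of $G/O$. In Section~\ref{sec:twist} we prove Theorem~\ref{thm:main}, in Section~\ref{sec:signature} we finish the proof of Theorem~\ref{thm:smooth}, and in Section~\ref{sec:sharp} we prove Theorem~\ref{thm:sharp}.

\section{Background on tubes}\label{sec:tubes}

\subsection{Twisted generating functions}

We follow \cite{ACGK,AACK}. A \emph{tube function} is a $C^1$ function $\IR^k\to\IR$ that is positively homogeneous of degree $2$, has no critical point other than $0$, and can be deformed through such functions to a nondegenerate quadratic form. Tube functions form a monoid $\sT$ under direct sum. It contains the monoid $\sQ$ of forms $\frac12\langle ov,v\rangle$ with $o$ symmetric and orthogonal. We write $\nabla$ for the fiberwise gradient.

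\begin{defn}
A \emph{twisted tube} over a compact manifold $Y$ consists of a finite ordered open cover $(Y_i)$ and maps $g_i\colon Y_i\to\sT$ and $q_{ij}\colon Y_i\cap Y_j\to\sQ$, for $i<j$, such that
\[ g_i\oplus q_{ij}=g_j,\qquad q_{ij}\oplus q_{jl}=q_{il}. \]
A \emph{twisted generating function of tube type} consists in addition of generating functions $f_i\colon Y_i\times\IR^{k_i}\to\IR$ such that $f_i\oplus q_{ij}=f_j$ and $\nabla f_i-\nabla g_i$ is bounded.
\end{defn}

Concordance classes of twisted tubes correspond to homotopy classes of maps from $Y$ to the bar construction $\sF\coloneqq B(\sT,\sQ)$ \cite[Proposition A.16]{ACGK}. The set where a tube function is negative has the homotopy type of a sphere. Remembering only this sphere gives a map
\[ \xi\colon\sF\longrightarrow BG/BO=B(G/O). \]
Choose $r\geq\max k_i$. The matrices $1\oplus\nabla q_{ij}\oplus1\in O(r)$ are the transition functions of a vector bundle $E\to Y$. The maps $\nabla g_i\oplus1$ glue to a fiberwise proper map $E\to\IR^r$ of degree $\pm1$. This defines the \emph{twisted derivative} $\nu\colon\sF\to G/O$.

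\begin{thm}[{\cite{ACGK}, \cite[Theorems 1--3 and Section 3]{AACK}}]\label{thm:gf}
\leavevmode
\begin{enumerate}
\item Every nearby Lagrangian has a twisted generating function of tube type. It has an untwisted one if its stable Gauss map is null-homotopic.
\item If a closed Legendrian in $J^1Q$ has a twisted generating function, with no condition at infinity, then its stable Gauss map is pulled back from the map $Q\to U/O=B(\IZ\times BO)$ classifying the cocycle $(q_{ij})$. For functions of tube type this map factors through $\xi$.
\item If $c\colon Q\to\sF$ classifies a function as in \textup{(i)}, then $\nu c$ is the normal invariant of $\pi$.
\item The map $\nu$ is the composition of $\xi$ with a $2$-torsion map $B(G/O)\to G/O$.
\end{enumerate}
\end{thm}

\begin{defn}\label{dfn:twist}
A \emph{twist} of $L$ is a class $\xi c\in[Q,B(G/O)]$ with $c$ as in Theorem~\ref{thm:gf}(iii).
\end{defn}

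\subsection{The Hatcher--Waldhausen map}

Let $\sP^m$ be Waldhausen's space of partitions of $D^N\times[0,1]$ whose lower part is a collar with $m$ trivial handles of the same even index. It is stabilized with respect to the index and the coindex. The space $T\coloneqq\sP^1$ is the stable space of tubes, and it is equivalent to the stabilization of a component of $\sT$; see \cite[Section 3.6]{AIS}. Quadratic forms give the \emph{rigid tube map} $BO\to T$. It sends $V\subset\IR^N$ to the handle whose core is the upper hemisphere of $S(V\oplus\IR)$.

\begin{thm}[{\cite[Sections 1--3]{Wald}}]\label{thm:wald}
The homotopy type and the homology of the handles define maps
\[ \sP^m\longrightarrow B\GL_m(\IS)\longrightarrow B\GL_m(\IZ), \]
which take juxtaposition to direct sum. After group completion they become the natural maps $\varOmega^\infty\IS\to\varOmega^\infty K(\IS)\to\varOmega^\infty K(\IZ)$. The map $T\to BG$ is the homotopy pullback of $\varOmega^\infty\IS\to\varOmega^\infty K(\IS)$, so its fiber is $\sH$. The composition $BO\to T\to BG$ is the $J$-homomorphism.
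\end{thm}

The map $\hw\colon G/O\to\sH$ is induced by $BO\to T$ on fibers over $BG$. Its restriction to $G$ is therefore the composition
\begin{equation}\label{eq:units}
G=\varOmega BG\longrightarrow\varOmega^{\infty+1}K(\IS)\longrightarrow\sH .
\end{equation}
The space $\sH$ is simply connected and of finite type. The map $\hw$ is an isomorphism on $\pi_2\cong\IZ/2$ \cite{BW,Rog} and a rational equivalence \cite{Bok}.

\begin{lem}\label{lem:fibration}
There is a fiber sequence $G/O\xrightarrow{\hw}\sH\to\sF\xrightarrow{\xi}B(G/O)$. In particular $\sF$ is simply connected and rationally trivial.
\end{lem}
\begin{proof}
The sequence $*\to\sF\to B(G/O)$ is obtained from $BO\to T\to BG$ by taking homotopy orbits for the action of quadratic forms. This does not change the fibers over the last space, or the map between them.
\end{proof}

\section{The trace of a unit}\label{sec:trace}

\begin{notn}
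In Sections~\ref{sec:trace}--\ref{sec:bso} we fix a prime $p$, and all spectra and infinite loop spaces are implicitly $p$-completed.
\begin{enumerate}
\item Let $C_m\subset S^1$ be the subgroup of order $p^m$, and let $P$ be a finite $p$-group.
\item Let $\IA(P)$ be the $K$-theory spectrum of finite $P$-sets. By the Segal conjecture \cite{Car}, $\IA(P)\simeq F(BP_+,\IS)$.
\item Let $A(P)=\pi_0\IA(P)$ be the $p$-completed Burnside ring. For $x\in A(P)$ and $H\leq P$, let $x_H\in\IZ_p$ be the number of $H$-fixed points.
\end{enumerate}
\end{notn}

The numbers $x_H$ determine $x$, and $x_H\equiv x_1\bmod p$. If $SG\subset G$ is the identity component, then $[BP,SG]=\{u\in A(P)\mid u_1=1\}$.

A finite $C_m$-set is the disjoint union of a free part and a part on which $C_1$ acts trivially. Taking the free part defines a projection $\IA(C_m)\to\varSigma^\infty_+BC_m$, which takes restriction to transfer. The circle transfers give an equivalence $\varSigma\varSigma^\infty_+BS^1\simeq\holim_m\varSigma^\infty_+BC_m$ \cite[Section 5]{BHM}. Starting with the trace of B\"okstedt--Hsiang--Madsen, we obtain
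\[ K(\IS)\longrightarrow\THH(\IS)^{hS^1}=F(BS^1_+,\IS)\longrightarrow\holim_m\IA(C_m)\longrightarrow\varSigma\varSigma^\infty_+BS^1 . \]
The target has $\pi_0=0$, so this map factors through $\Wh$.

\begin{defn}
Let $y\colon\sH\to\varOmega^\infty\varSigma^\infty_+BS^1$ be the resulting map. Let $\lambda\colon\sH\to\varOmega^\infty_0\IS$ be its composition with the map induced by $BS^1\to*$. We also write $y$ and $\lambda$ for their restrictions along \eqref{eq:units}.
\end{defn}

Suppose $p^m\geq|P|$. Let $\chi\colon H\to S^1$ be a character of a subgroup $H\leq P$, with order $|\chi|$ and graph $\varGamma_\chi\leq P\times C_m$. For a finite $(P\times C_m)$-set $X$, let $f_\chi(X)$ be the number of free $C_m$-orbits in $X^{\varGamma_\chi}$.

By \cite{MSZ}, $[BP,\varOmega^\infty\varSigma^\infty_+BS^1]$ is the free $\IZ_p$-module on the transitive $C_m$-free $(P\times C_m)$-sets, so $f_\chi$ is defined on it. For such a set, $f_\chi(X)$ counts the $H$-fixed points of $X/C_m$ with a prescribed isotropy character. Hence $f_\chi$ is independent of $m$ on this module, and
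\begin{equation}\label{eq:sum}
\lambda(u)_H=\sum_{\chi\colon H\to S^1}f_\chi(y(u)).
\end{equation}

\begin{prop}\label{prop:log}
Up to a universal sign, for all $u\in[BP,SG]$ and $\chi\colon H\to S^1$ we have
\[ f_\chi(y(u))=\frac{\log u_{\ker\chi}}{|\chi|}-\frac{\log u_{\ker\chi^p}}{\max(p,|\chi|)}, \]
where $\log$ is the $p$-adic logarithm.
\end{prop}
\begin{proof}
Let $C=C_m$ with $m$ large, and identify it with $\IZ/p^m$ using the generator $\gamma=e^{2\pi i/p^m}$. Call a quantity \emph{negligible} if it is annihilated by a positive integer independent of $m$. Put
\[ R_*=\pi_*\IA(P\times C)=\pi^{-*}(BP\times BC), \]
and let $t\in R_1$ be the restriction of the trace of $u$.

The circle $S^1/C$ acts on $BC=ES^1/C$. Pulling back $x\in R_0$ along the action gives a class $x+\sigma\,dx$, where $\sigma$ generates $\pi^1(S^1)$ and $dx\in R_1$. If $X$ is a finite $(P\times C)$-set, then $dX$ is, up to a universal sign, the class of its automorphism $\gamma$.

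Let $N(u)\in R_0$ be the norm of $u$, given on self-maps of spheres by $g\mapsto g^{\wedge C}$. For a subgroup $\varGamma\leq P\times C$ with image $\overline\varGamma$ in $C$, we have
\begin{equation}\label{eq:norm}
N(u)_\varGamma=(u_{\varGamma\cap P})^{[C:\overline\varGamma]} .
\end{equation}
This is clear for equivariant self-maps of representation spheres, and follows in general by continuity.

\emph{Step 1: $t=\pm N(u)^{-1}dN(u)$ up to a negligible element.}
Write $\sL$ for the free loop space. The $S^1$-equivariant map of commutative ring spectra $\varSigma^\infty_+\sL BG=\THH(\IS[G])\to\THH(\IS)=\IS$ gives an $S^1$-invariant multiplicative map $\sL BG\to G$. Precomposing with the $p^m$-fold iteration $\sL BG\to(\sL BG)^C$ gives an $H$-map
\[ \varPsi\colon\sL BG\longrightarrow\maps(BC,G). \]
It intertwines loop rotation with the action of $S^1/C$ on $BC$. By the construction of the trace through the edgewise subdivided cyclic bar construction \cite{BHM}, $\varPsi$ restricts to the trace on constant loops and to the norm on based loops.

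Regard $u$ as a family of based loops and rotate it, to get a map $S^1\times BP\to\sL BG\simeq BG\times G$. Its homotopy class is the product of three classes: the family of constant loops adjoint to $u$, the family $u$ itself, and an element $v\in[S^1\wedge BP_+,G]$. The last group is $\pi_1\IA(P)$, which is finite and independent of $m$. Applying $\varPsi$ gives
\[ N(u)+\sigma\,dN(u)=(1\pm\sigma t)\,N(u)\,(1+\sigma v') \]
with $v'$ negligible. Comparing coefficients of $\sigma$ proves the claim.

\emph{Step 2: a determinant.}
An automorphism of a finite $(P\times C)$-set $X$ restricts to the free part of the $C$-set $X^{\varGamma_\chi}$. This gives an element of a wreath product $C\wr\varSigma_l$, and we take the sum of its $C$-coordinates. We obtain a homomorphism $\det_\chi\colon R_1\to\IZ/p^m$. We claim that
\begin{equation}\label{eq:det}
\det\nolimits_\chi(W\cdot dX)=\pm W_{\varGamma_\chi}\,f_\chi(X)\qquad\text{for }W,X\in R_0 .
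\end{equation}
After passing to fixed points it suffices to consider the automorphism $1\times\gamma$ of $C/D\times C/D'$. This set is free if $D$ or $D'$ is trivial, and has no free orbit otherwise. If $D'=1$, then each of the $[C:D]$ coordinates is $\gamma$. If $D=1\neq D'$, then each coordinate is trivial. This proves \eqref{eq:det}.

\emph{Step 3: $\det_\chi t=\pm f_\chi(y(u))$ up to a negligible element.}
The homomorphism $\det_\chi$ vanishes on the summand of $R_1$ where $C_1$ acts trivially. By the definition of $y$, the free summand of $t$ is the circle transfer of $y(u)$. Represent $y(u)$ by a $\IZ_p$-linear combination $X$ of $C$-free sets. The pullback of the circle bundle $BC\to BS^1$ along itself is the trivial bundle $(S^1/C)\times BC$, and its other projection is the action map. Thus the circle transfer of $X$ is $\pm dX$ plus a multiple of the Hopf map $\eta$. Since $2\eta=0$, the claim follows from \eqref{eq:det}.

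\emph{Step 4: passing to the limit.}
Put $a=u_{\ker\chi}$ and $b=u_{\ker\chi^p}$. By \eqref{eq:norm}, the virtual $C$-set $N(u)^{\varGamma_\chi}$ has $a^{p^m/|\chi|}$ elements, of which $b^{p^m/\max(p,|\chi|)}$ are fixed by $C_1$. By Steps 1--3,
\[ f_\chi(y(u))\equiv\pm\,a^{-p^m/|\chi|}\cdot\frac{a^{p^m/|\chi|}-b^{p^m/\max(p,|\chi|)}}{p^m}\pmod{p^{m-e}} \]
for some $e$ independent of $m$. Now let $m\to\infty$.
\end{proof}

\begin{rem}
Step 1 is a version in families of the standard $d\log$ formula for the trace of a unit, cf.\ \cite{GH}. The resulting expression is modeled on the logarithms of Oliver and of Rezk \cite{Oli,Rez}.
\end{rem}

\begin{cor}\label{cor:triangular}
The map $\lambda\colon[BP,SG]\to A(P)$ takes products to sums. Suppose that $u_{H'}=1$ for every proper subgroup $H'<H$, and that $H$ has $p^s$ characters of order dividing $p$. Then
\[ \lambda(u)_H=\pm(1-p^{s-1})\log u_H . \]
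\end{cor}
\begin{proof}
Combine \eqref{eq:sum} with Proposition~\ref{prop:log}. Under the hypothesis, the first term of the formula contributes only when $\chi=1$, and the second only when $\chi^p=1$.
\end{proof}

The factor $1-p^{s-1}$ is a unit when $H$ is not cyclic, because then $s\geq2$.

\section{The cokernel of \texorpdfstring{$J$}{J}}\label{sec:cok}

\begin{notn}
Let $\Cok$ be the identity component of the fiber of $\varOmega^\infty\IS\to\varOmega^\infty L_{K(1)}\IS$, with its map $\kappa\colon\Cok\to\varOmega^\infty_0\IS$. Let $j\colon\Cok\to G/O$ be the composition of $1+\kappa\colon\Cok\to SG$ with the projection.
\end{notn}

We use the following classical facts, due to Sullivan, Tornehave, May and Hodgkin--Snaith; see \cite[Chapter 5]{MM}, \cite[Chapters V and VIII]{May} and \cite{HS}.

\begin{thm}\label{thm:classical}
The space $\Cok$ is $(2p-2)$-connected and has finite homotopy groups. Moreover:
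\begin{enumerate}
\item The map $\kappa$ has a left homotopy inverse $\rho$.
\item There is a map $\alpha\colon BSO\to G/O$ such that $j\cdot\alpha\colon\Cok\times BSO\to G/O$ is an equivalence.
\item The space $\Cok$ is $K(1)$-acyclic. Hence every map from it to $BSO$, or to $\varOmega^\infty L_{K(1)}\IS$, is null-homotopic.
\end{enumerate}
\end{thm}

Let $\fc(P)$ be the kernel of the ring map $A(P)\to(L_{K(1)}\IS)^0(BP)$. By (i), $\kappa$ identifies $[BP,\Cok]$ with this ideal. By (iii), $\lambda\circ(1+\kappa)$ lifts through $\kappa$. So $\lambda$ maps $1+\fc(P)$ to $\fc(P)$.

\begin{lem}\label{lem:divisible}
Let $z\in\fc(P)$ and $H\leq P$, and suppose that $z_{H'}=0$ for all proper $H'<H$. If $H$ is cyclic, then $z_H=0$. In general $z_H\in2p\IZ_p$.
\end{lem}
\begin{proof}
The image of $z$ in $KU^0(BP)$, which is the $p$-completed representation ring, is zero. So its permutation character vanishes, which is the first claim. In particular $z_1=0$, and hence $z_H\in p\IZ_p$.

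Suppose that $p=2$ and $z_H\equiv2\bmod4$. After restricting and multiplying by a unit of $\IZ_2$, we may assume that $H=P$ and $z_P=-2$. Let $W$ be the real regular representation of the quotient of $P$ by its Frattini subgroup. Then $\dim W^{H'}$ is odd only for $H'=P$. So the antipodal map of $S^W$ has the same fixed point degrees as $1+z$, and $1+z$ lies in the image of $[BP,O]$. It therefore vanishes in $[BP,G/O]$. Since $j$ has a left inverse we get $z=0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:onto}
The map $\lambda\colon1+\fc(P)\to\fc(P)$ is surjective.
\end{prop}
\begin{proof}
List the conjugacy classes of subgroups $H_1,H_2,\dots$ in nondecreasing order of size. Let $z\in\fc(P)$ be nonzero, and let $H=H_l$ be the first subgroup with $z_H\neq0$. By Lemma~\ref{lem:divisible}, $H$ is not cyclic, and $\log$ maps $1+z_H\IZ_p$ onto $z_H\IZ_p$. By Corollary~\ref{cor:triangular} there is $a\in\IZ_p$ with $\lambda(1+az)_H=z_H$, and $\lambda(1+az)$ vanishes at $H_1,\dots,H_{l-1}$. Thus $z-\lambda(1+az)\in\fc(P)$ vanishes at $H_1,\dots,H_l$. Since $\lambda$ is a homomorphism, we conclude by descending induction on $l$.
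\end{proof}

\begin{thm}\label{thm:cok}
For every prime $p$, the composition $\phi=\rho\circ\lambda\circ\hw\circ j$ is a self-equivalence of $\Cok$.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:onto}, every map $BP\to\Cok$ factors through $\phi$. Fix a degree $d$ and let $P$ be a Sylow $p$-subgroup of $\varSigma_l$ with $l\gg d$. By the Barratt--Priddy--Quillen theorem, the composition
\[ BP\longrightarrow B\varSigma_l\longrightarrow\varOmega^\infty_0\IS\overset{\rho}{\longrightarrow}\Cok \]
is onto on $H_d(-;\IF_p)$. Hence $\phi$ is onto on the finite group $H_d(\Cok;\IF_p)$, and so it is bijective there. As $\Cok$ is simply connected and $p$-complete, $\phi$ is an equivalence.
\end{proof}

\section{The factor \texorpdfstring{$BSO$}{BSO}}\label{sec:bso}

\subsection{Reduction to low degrees}

\begin{lem}\label{lem:atomic}
A self-map $g$ of $BSO$ that is an isomorphism on $\pi_d$ for $d\leq2p-2$ is an equivalence.
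\end{lem}
\begin{proof}
The indecomposables of $H^*(BSO;\IF_p)$ have a basis $z_m$. For $p=2$ we take $z_m=w_{m+1}$ with $m\geq1$. For odd $p$ we take the Chern class $c_{m+1}$ of the complexification, with $m$ odd. The Wu formula reads $P^kz_m=\binom mkz_{m+k(p-1)}$, where $P^k=Sq^k$ if $p=2$.

Write $g^*z_m=a_mz_m$. Taking $k=m$ gives $a_m=a_{pm}$, and taking $k=1$ gives $a_m=a_{m+p-1}$ when $p\nmid m$. If $m=ps+l$ with $0\leq l<p$, it follows that $a_m=a_{p(s+l)}=a_{s+l}$. So every $a_m$ equals one with $m<p$. For $m<p$, the class $z_m$ has degree at most $2p-2$ and is nonzero on a generator of the homotopy group in that degree, so $a_m\neq0$. Thus $g^*$ is onto, and hence bijective.
\end{proof}

\begin{lem}\label{lem:criterion}
Suppose that there is a map $s\colon\sH\to BSO$ such that $s\circ\hw$ is an isomorphism on $\pi_d$ for $d\leq2p-2$. Then $\hw$ has a left homotopy inverse.
\end{lem}
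\begin{proof}
Consider the self-map $(\rho\lambda,s)\circ\hw\circ(j\cdot\alpha)$ of $\Cok\times BSO$. On homotopy groups it is a triangular matrix, by Theorem~\ref{thm:classical}(iii). Its diagonal entries are isomorphisms by Theorem~\ref{thm:cok} and Lemma~\ref{lem:atomic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hw} for $p=2$]
Rognes \cite{Rog} constructs a $9$-connected map of $2$-complete spectra $M\colon\Wh\to\varSigma\,g/o_\oplus$, where $\varOmega^\infty g/o_\oplus\simeq G/O$. Let $s$ be $\varOmega^{\infty+1}M$ followed by the projection to $BSO$. Both $s$ and $\hw$ are isomorphisms on $\pi_2$, so Lemma~\ref{lem:criterion} applies.
\end{proof}

\subsection{Degree \texorpdfstring{$2p-2$}{2p-2}}

\begin{notn}
For the rest of this section $p$ is odd and $C=C_1$. Let $\zeta$ be a primitive $p$-th root of unity. Let $\ell$ be the standard character of $C$, and let $x=c_1(\ell)\in H^2(BC;\IZ)$.
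\end{notn}

\begin{prop}\label{prop:adams}
Let $s_0\colon\sH\to BU$ be the composition of $y$ with the map induced by the tautological line bundle on $BS^1$. Then $s_0\circ\hw$ is an isomorphism on $\pi_{2p-2}$.
\end{prop}
\begin{proof}
Let $u=1+p-[C]\in A(C)$, so that $u_1=1$ and $u_C=1+p$. Put $b=\log(1+p)$. By Proposition~\ref{prop:log}, the character of $s_0(u)$ is $0$ at the identity, and at $g\neq1$ it is
\[ \sum_\chi\chi(g)f_\chi(y(u))=\pm\Big(\frac{p-1}{p}\,b-\frac bp\sum_{\chi\neq1}\chi(g)\Big)=\pm b . \]
So $s_0(u)$ is the unit $\pm b/p$ times $p-\sum_{a=0}^{p-1}\ell^a$. The regular representation has total Chern class $1-x^{p-1}$. Hence $c_{p-1}(s_0(u))\neq0$ modulo $p$.

The space $SG$ is $(2p-4)$-connected and $\pi_{2p-3}(G/O)=0$. So on the $(2p-2)$-skeleton of $BC$, the image of $u$ in $G/O$ factors through the top cell $S^{2p-2}$. The resulting element of $\pi_{2p-2}(G/O)\cong\IZ_p$ has an image in $\pi_{2p-2}BU\cong\IZ_p$ that is not divisible by $p$.
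\end{proof}

\subsection{Lens spaces and cyclotomic units}

Let $\varPhi$ be the fiber of $\varOmega^\infty\IS\to\varOmega^\infty K(\IZ)$, with boundary map $\partial\colon\varOmega^{\infty+1}K(\IZ)\to\varPhi$. An oriented family of tubes has trivialized homology. By Theorem~\ref{thm:wald}, its difference with the standard tube therefore defines a map to $\varPhi$. Restricting to rigid tubes gives $\tau\colon BSO\to\varPhi$. By construction, the restriction of $\tau$ to $G/O$ is $\hw$ followed by the linearization map $\sH\to\varPhi$.

A unit $A\in\IZ[C]^\times$ is an automorphism of the local system $\IZ[C]$ on $BC$. It thus defines a class $[A]\in[BC,\varOmega^{\infty+1}K(\IZ)]$.

\begin{lem}\label{lem:lens}
Let $V$ and $V'$ be unitary representations of $C$ without fixed vectors, both of real dimension $k\geq4$. Let $h\colon S(V)\to S(V')$ be an equivariant map of degree one, and let $A\in\IZ[C]^\times$ represent the Whitehead torsion of $h/C$. Then $\tau(V)-\tau(V')=\pm\partial[A]$ on every finite skeleton of $BC$.
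\end{lem}
\begin{proof}
Embed $V$ and $V'$ in a representation $U$ without fixed vectors, with $\dim U\gg k$. Put $Z=D(U)\times[-1,1]\times[0,1]$. Place the rigid tubes $T_V$ and $T_{V'}$ invariantly in the half of $Z$ over $[-1,0)$, so that their cores have the same pole. Let $Y$ be a free orbit of trivial $k$-handles in the other half. We will construct an equivariant isotopy of partitions from $T_V\cup Y$ to $T_{V'}\cup Y$.

Let $M_0$ be the union of the collar and a small ball around the pole. Let $Z'$ be the complement in $Z$ of the fixed set and of the interior of $M_0$, and put $\partial_0=Z'\cap M_0$. The action on $Z'$ is free. Both $Z'$ and the two components of $\partial_0$ are highly connected, so their quotients agree with $BC$ in the range of dimensions that matters here. Outside $M_0$, the core of $T_V$ is a cylinder $S(V)\times[0,1]$ joining the two components of $\partial_0$. So $T_V\cup Y$ is the union of $M_0$ and the preimage of a regular neighborhood in $Z'/C$ of
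\[ K\vee S^k,\qquad K=(\partial_0\cup S(V)\times[0,1])/C . \]
The same holds for $V'$, with a complex $K'$.

By the connectivity of $\partial_0$, the map $h$ induces a homotopy equivalence $K\to K'$ relative to $\partial_0/C$. It has torsion $A^{\pm1}$ in the Whitehead group of $\pi_1K=C$. Extend it over the wedge summand $S^k$ by multiplication with the inverse of this unit. We get a simple homotopy equivalence $K\vee S^k\to K'\vee S^k$. By the connectivity of $Z'$, it commutes up to relative homotopy with the inclusions into $Z'/C$.

By general position, we may now isotope the first regular neighborhood into the second so that the inclusion realizes this equivalence. The region between them is an $s$-cobordism, hence a product. So the two neighborhoods are isotopic. Lifting to $Z$ gives the desired isotopy. On the homology $\IZ\oplus\IZ[C]$ of the handles it induces $1\oplus A^{\mp1}$.

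Take the Borel construction over a finite skeleton $B$ of $BC$, and stabilize by a complement of the bundle associated to $U$. We obtain a homotopy between the maps $T_V+Y$ and $T_{V'}+Y$ from $B$ to $\sP^{1+p}$. After group completion this is a null-homotopy of $T_V-T_{V'}$ in $\varOmega^\infty\IS$. Its image in $\varOmega^\infty K(\IZ)$ differs from the null-homotopy given by the orientations by $\pm[A]$, which is the claim.
\end{proof}

For even $i$ with $2\leq i\leq p-3$, put
\[ \varepsilon_i=\prod_{a=1}^{p-1}(1-\zeta^a)^{a^i}\in\IQ(\zeta)^\times/(\IQ(\zeta)^\times)^p . \]
Up to exponents prime to $p$, these are the cyclotomic units of \cite[Section 8.3]{Was}. By \cite[Theorem 8.14]{Was}, $p$ is exceptional if and only if some $\varepsilon_i$ is trivial.

\begin{prop}\label{prop:cyclotomic}
Let $i$ be even with $2\leq i\leq p-3$. Linearization identifies $\pi_{2i}\sH$ with $\pi_{2i+1}K(\IZ)$. The map $\hw$ is nonzero on $\pi_{2i}\otimes\IF_p$ if and only if $\varepsilon_i$ is nontrivial.
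\end{prop}
\begin{proof}
We have $\pi_d\IS=0$ for $0<d<2p-3$, so $K(\IS)\to K(\IZ)$ is $(2p-2)$-connected. Hence $G/O\to BSO$, $\sH\to\varPhi$ and $\partial$ are isomorphisms on $\pi_d$ for $d\leq2p-5$. This gives the first claim, and reduces the second to the same claim for $\tau$.

Choose positive multiples $n_a$ of $p-1$ with $n_a\equiv a^{-i}\bmod p$, for $1\leq a\leq p-1$. Their sum $n'$ is divisible by $p$. Put
\[ V=\bigoplus_a(\ell^a)^{\oplus n_a},\qquad V'=\ell^{\oplus n'} . \]
Since $\prod a^{n_a}\equiv1\bmod p$, there is an equivariant map $S(V)\to S(V')$ of degree one. Its Whitehead torsion is represented by a unit $A$. Up to inversion and roots of unity, the image of $A$ in $\IQ(\zeta)$ is the quotient of Reidemeister torsions
\[ \prod_a\Big(\frac{\zeta^{a^{-1}}-1}{\zeta-1}\Big)^{n_a}, \]
see \cite[Section 12]{Mil}. Modulo $p$-th powers this is $\varepsilon_i$.

Let $B$ be the standard $2i$-skeleton of $BC$ and let $q\colon B\to S^{2i}$ be the pinch map. The group $\widetilde{KO}(B)$ is filtered with quotients $H^{4d}(B;\IZ)\cong\IZ/p$, and these are detected by Pontryagin classes because $i<p$. Modulo $p$, the power sum $\sum_an_aa^{2d}$ is $0$ for $0<2d<i$ and $-1$ for $2d=i$. So on $B$ the bundle $V'$ is stably trivial, and $V$ is stably $q^*v$ for some $v\in\pi_{2i}BSO$ not divisible by $p$. Lemma~\ref{lem:lens} gives
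\begin{equation}\label{eq:lens}
q^*\tau_*(v)=\pm[A]\quad\text{in }[B,\varOmega^{\infty+1}K(\IZ)] .
\end{equation}

Let $\beta\in\pi_2(\varSigma^\infty_+BC;\IZ/p)$ be the Bott element. Since $i<p$, its Pontryagin power $\beta^i$ is nonzero in $H_{2i}(BC;\IF_p)$. It factors through $B$, with nonzero degree on the top cell. Evaluating \eqref{eq:lens} on $\beta^i$ shows that $\tau_*(v)$ reduces modulo $p$ to a unit multiple of
\[ \trf(A\beta^i)\in K_{2i+1}(\IZ;\IZ/p), \]
where $\trf\colon K(\IZ[C])\to K(\IZ)$ is restriction of scalars.

Inverting $p$ does not change $K_{2i+1}(\IZ;\IZ/p)$. It splits $\IZ[C]$ as $\IZ[1/p]\times\IZ[1/p,\zeta]$, and $\beta$ vanishes in the first factor. Extension of scalars from $\IZ[1/p]$ to $\IZ[1/p,\zeta]$ is injective on mod $p$ $K$-theory, and it takes a transfer to the sum of the Galois conjugates. The automorphism $\zeta\mapsto\zeta^b$ multiplies $\beta$ by $b$ and raises $\varepsilon_i$ to the power $b^{-i}$. Roots of unity contribute nothing to the sum, because $i+1$ is odd. So $\trf(A\beta^i)$ maps to $\pm\varepsilon_i\beta^i$.

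If $\varepsilon_i$ is trivial, this is zero. Otherwise, by Chebotarev's theorem, $\varepsilon_i$ is not a $p$-th power in some residue field $F$ of $\IZ[1/p,\zeta]$. The ring $K_*(F;\IZ/p)$ is $\IF_p[\beta]\otimes\varLambda(F^\times/p)$ \cite[Section IV.2]{Wei}, so $\varepsilon_i\beta^i\neq0$.
\end{proof}

\begin{rem}
The classes $\trf(\varepsilon_i\beta^i)$ are Soul\'e's cyclotomic elements \cite{Sou}. The relation between $K_*(\IZ)$ and the Kummer--Vandiver conjecture is due to Kurihara \cite{Kur}.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:hw} for odd $p$]
If $p$ is exceptional, then by Proposition~\ref{prop:cyclotomic} the map $\hw$ is zero on some $\pi_{2i}(G/O)\otimes\IF_p\cong\IF_p$. So it has no left inverse.

Suppose that $p$ is not exceptional. For each even $i$ with $2\leq i\leq p-3$, the spectrum $L_{K(1)}K(\IZ)$ then has a summand which carries $\pi_{2i+1}$ and is equivalent to the $(2i+1)$-fold suspension of the periodic Adams summand. This is \cite[12.2]{DM}; see also \cite[Section 5]{BM}. By the Quillen--Lichtenbaum theorem, we obtain a map from $K(\IZ)$ to the corresponding summand of $\varSigma KU$ that is an isomorphism on $\pi_{2i+1}\cong\IZ_p$. Since $\pi_0\varSigma KU=0$, it induces a map $s_i\colon\sH\to BU$. By Proposition~\ref{prop:cyclotomic}, $s_i\circ\hw$ is an isomorphism on $\pi_{2i}$.

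Project $s_0$ to the summand of $BU$ carrying $\pi_{2p-2}$, add the maps $s_i$, and compose with the realification $BU\to BSO$. By Proposition~\ref{prop:adams}, the result satisfies the hypothesis of Lemma~\ref{lem:criterion}.
\end{proof}

\section{Vanishing of the twist and of the normal invariant}\label{sec:twist}

From now on spaces are no longer implicitly completed.

\begin{lem}\label{lem:null}
Let $\varOmega B\to H\to F\to B$ be a fiber sequence of connected spaces. If $\varOmega B\to H$ has a left homotopy inverse, then $F\to B$ is null-homotopic.
\end{lem}
\begin{proof}
The left inverse defines a map $H\to F\times\varOmega B$ over $F$ that is an equivalence on fibers. So $H\to F$ has a section, and $F\to B$ factors through the null-homotopic map $H\to B$.
\end{proof}

\begin{thm}\label{thm:universal}
Let $Y$ be a finite complex and let $c\colon Y\to\sF$ be a map.
\begin{enumerate}
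\item The class $\xi c$ has finite order. If $p$ divides this order, then $p$ is exceptional and $H^*(Y;\IZ)$ has $p$-torsion.
\item The map $\nu c$ is null-homotopic.
\end{enumerate}
\end{thm}
\begin{proof}
The groups $[Y,B(G/O)]$ and $[Y,G/O]$ are finitely generated, and completing the target at $p$ tensors them with $\IZ_p$. Completion preserves the fiber sequence of Lemma~\ref{lem:fibration}. By Theorem~\ref{thm:hw} and Lemma~\ref{lem:null}, the $p$-completion of $\xi$ is null-homotopic unless $p$ is exceptional. Taking $p=2$ shows that $\xi c$ has finite order. By Theorem~\ref{thm:gf}(iv), $\nu c$ vanishes after $2$-completion and is $2$-torsion. This proves (ii).

It remains to consider an odd prime $p$ at which $H^*(Y;\IZ)$ has no torsion. Complete at $p$. The map $1+\kappa$ is the inclusion of the identity component of the fiber of $\GL_1(\IS)\to\GL_1(L_{K(1)}\IS)$, so $j$ is an infinite loop map. We get a fiber sequence of infinite loop spaces
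\[ B\Cok\longrightarrow B(G/O)\longrightarrow D, \]
where $\pi_*D\cong\pi_{*-1}BSO$ is torsion-free by Theorem~\ref{thm:classical}(ii). The Atiyah--Hirzebruch spectral sequence collapses, so $[Y,D]$ is torsion-free. Hence $\xi c$ lifts to $B\Cok$, and $c$ lifts to the pullback $\sF'\to B\Cok$ of $\xi$. The connecting map of this pullback is $\hw\circ j$, which has a left inverse by Theorem~\ref{thm:cok}. Lemma~\ref{lem:null} shows that $\xi c$ vanishes at $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first part is Theorem~\ref{thm:universal}(i). Suppose that $H^*(Q;\IZ)$ has no torsion at exceptional primes. Then every twist of $L$ vanishes, and so does the stable Gauss map by Theorem~\ref{thm:gf}(ii). By Theorem~\ref{thm:gf}(i), $L$ has an untwisted generating function of tube type. Its family of spheres is a map $Q\to BG$ whose image in $B(G/O)$ is a twist of $L$. So it is the spherical fibration of a stable vector bundle $V$. Adding a family of quadratic forms whose negative eigenbundle is a stable inverse of $V$ makes it trivial.
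\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}, except for \textup{(ii)} when $n\equiv3\bmod4$]
The normal invariant is trivial by Theorems~\ref{thm:gf}(iii) and~\ref{thm:universal}(ii). Its image in $[Q,BO]$ is the difference of the stable tangent bundles. Since $\pi$ is simple, the $\pi$--$\pi$ theorem \cite{Wall} shows that $L\times D^3\to Q\times D^3$ is homotopic as a map of pairs to a diffeomorphism when $n\geq3$. Restricting to the boundary proves (i).

Let $Q$ be simply connected and $n\geq5$. By the surgery exact sequence, the class of $\pi$ in the structure set lies in the orbit of the identity under $L_{n+1}(\IZ)$. This group is zero when $n$ is even. When $n\equiv1\bmod4$ it is $\IZ/2$, and it acts by connected sum with the Kervaire sphere.
\end{proof}

\section{The signature of a normal cobordism}\label{sec:signature}

\begin{notn}
In this section $Y$ is a compact oriented manifold with a twisted tube $(g_i,q_{ij})$, and $E\to Y$ is the rank $r$ bundle from Section~\ref{sec:tubes}. Let $X=E\oplus\IR^r$, with the involution $\iota(a,b)=(a,-b)$. Homology has rational coefficients.
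\end{notn}

Since $\sF$ is simply connected, the orientation local systems below are trivial. We orient $E$ so that the twisted derivative $E\to\IR^r$ has degree $+1$.

\subsection{Difference functions}

Over $Y_i$ write $a=(a',a'')\in\IR^{k_i}\times\IR^{r-k_i}$, and similarly for $b$. Put
\begin{equation}\label{eq:difference}
\varDelta(a,b)=g_i(a'+b')-g_i(a'-b')+2\langle a'',b''\rangle .
\end{equation}
For $q=\frac12\langle ov,v\rangle$ we have $q(a+b)-q(a-b)=2\langle oa,b\rangle$. So these formulas glue to a function $\varDelta$ on $X$, with $\varDelta\circ\iota=-\varDelta$.

\begin{defn}
A smooth function $\delta\colon X\to\IR$ is \emph{admissible} if $\delta\circ\iota=-\delta$ and, outside a compact set, $\delta$ is fiberwise homogeneous of degree $2$ and satisfies $|\nabla\delta-\nabla\varDelta|\leq\frac12|\nabla\varDelta|$. Put
\[ \theta=\tfrac12\,\partial_b\delta|_{b=0}\colon E\longrightarrow\IR^r,\qquad N=\theta^{-1}(0). \]
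We call $\delta$ \emph{generic} if $\theta$ is transverse to $0$, and every critical point of $\delta$ outside $N$ is nondegenerate and has nonzero critical value.
\end{defn}

Admissible functions form a convex set. It is nonempty, since we may smooth $\varDelta$ and take the odd part. The map $\theta$ is properly homotopic to the twisted derivative.

The critical points of $\delta$ on $E$ are the points of $N$. Adding a term $\langle s(a),b\rangle$, cut off evenly in $b$, makes $\theta$ transverse to $0$. Then $N$ is a Morse--Bott critical manifold, with normal model $2\langle\theta(a),b\rangle$. The other critical points form a compact set on which $\iota$ acts freely, so a further odd perturbation makes $\delta$ generic. We orient $N$ as the zero set of $\theta$.

\begin{lem}\label{lem:nochords}
Let $Y=Q$, with the twisted tube of a generating function $(f_i)$ for a nearby Lagrangian $L$. Then there is a generic admissible function whose critical set is exactly $N\cong L$.
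\end{lem}
\begin{proof}
Replace $g_i$ by $f_i$ in \eqref{eq:difference}. At a critical point we have $a''=b''=0$, and $a'+b'$ and $a'-b'$ are fiberwise critical points of $f_i$ defining the same point of $T^*Q$. Since $L$ is embedded, $b'=0$. So the critical set is $N\cong L$.

The fiberwise gradient of this function differs from $\nabla\varDelta$ by a bounded amount, while $|\nabla\varDelta|$ grows linearly. We can therefore interpolate to a close smoothing of $\varDelta$ on the annulus between radii $R$ and $2R$, for $R$ large, without creating critical points.
\end{proof}

\begin{prop}\label{prop:signature}
Let $\dim Y=4k$. Let $\delta$ be a generic admissible function, and suppose that all data are independent of the collar coordinate near $\partial Y$. If $\delta|_{\partial X}$ has no nonzero critical value, then $\sign N=\sign Y$.
\end{prop}
\begin{proof}
Write $X_s=\{\delta\leq s\}$ and $d=2k+r=\frac12\dim X$. For regular values $s<t$, put $H(s,t)=H_d(X_t,X_s)$. Let $H^\partial(s,t)$ be the same group for $\partial X$. Morse theory applies to $\delta$, because it is homogeneous and has no fiberwise critical points outside a compact set. The involution exchanges sublevel and superlevel sets, so there is a pairing
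\[ H(s,t)\otimes H(-t,-s)\longrightarrow\IQ,\qquad\langle x,x'\rangle=x\cdot\iota_*x' . \]
By Poincar\'e--Lefschetz duality, $x'$ pairs trivially with all of $H(s,t)$ if and only if it comes from $H^\partial(-t,-s)$.

Choose $\varepsilon>0$ smaller than every positive critical value, and $R$ larger than every fiberwise critical value. We have Thom isomorphisms
\[ H(-\varepsilon,\varepsilon)\cong H_{2k}(N),\qquad H(-R,R)\cong H_{2k}(Y). \]
The first comes from the Morse--Bott model. For the second, $(X_R,X_{-R})$ is a bundle of pairs over $Y$. In each fiber, a deformation of $g_i$ to a quadratic form deforms $\delta$ through odd functions to $2\langle oa,b\rangle$, where $\det o>0$ by our choice of orientation. So in both cases the model transverse to the base is $2\langle oa,b\rangle$ with $\det o>0$. Its descending disk $\{b=-oa\}$ meets its image under $\iota$ transversely in one point, with a sign depending only on $r$. The two pairings are therefore the intersection forms of $N$ and $Y$, multiplied by the same sign.

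Consider the Mayer--Vietoris sequence
\[ H(-R,\varepsilon)\overset{\varphi}{\longrightarrow}H(-R,R)\oplus H(-\varepsilon,\varepsilon)\overset{\psi}{\longrightarrow}H(-\varepsilon,R), \]
where $\psi$ is the difference of the two natural maps. Give the middle term the difference $\omega$ of the two forms. Its signature is $\pm(\sign Y-\sign N)$, and $\omega(\varphi x,w)=\langle x,\psi w\rangle$. In particular the image $\varLambda$ of $\varphi$ is isotropic.

If $w\in\varLambda^\perp$, then $\psi w$ comes from $H^\partial(-\varepsilon,R)$. By hypothesis, the map $H^\partial(-R,R)\to H^\partial(-\varepsilon,R)$ is an isomorphism. So $\psi w=\psi w'$ for some $w'$ coming from $H^\partial(-R,R)$. Then $w'$ lies in the radical of $\omega$, and $w-w'\in\varLambda$. Hence $\varLambda$ is its own orthogonal complement modulo the radical, and $\omega$ has signature zero.
\end{proof}

\begin{rem}
The duality used here is the familiar duality of generating family homology, see \cite{BST}. For closed $Y$, the statement is analogous to Hirzebruch's formula for the signature of an involution in terms of the self-intersection of its fixed set.
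\end{rem}

\subsection{Dimension \texorpdfstring{$4k-1$}{4k-1}}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}\textup{(ii)} for $n=4k-1$]
Let $c\colon Q\to\sF$ classify a twisted generating function of tube type for $L$. Since $\sF$ is rationally trivial, $\varOmega^{SO}_{4k-1}(\sF)\otimes\IQ=0$. So for some $m>0$, the disjoint union of $m$ copies of $(Q,c)$ bounds a compact oriented manifold $Y$ over $\sF$. After inserting a concordance in a collar, we get a twisted tube on $Y$ that restricts to the given one near each boundary component.

Use the function of Lemma~\ref{lem:nochords} near each boundary component, and extend it to a generic admissible function $\delta$ over $Y$. Then $\partial N$ consists of $m$ copies of $L$, and $\sign N=\sign Y$ by Proposition~\ref{prop:signature}.

Let $Y'$ be the finite complex obtained from $Y$ by identifying its $m$ boundary components with each other. The map to $\sF$ and the pair $(E,\theta)$ descend to $Y'$. By Theorem~\ref{thm:universal}(ii), after stabilization there are a trivialization of $E$ over $Y'$ and a fiberwise proper homotopy from $\theta$ to the identity. Make this homotopy transverse to $0$, first over $Q$ and then over $Y$. Over $Q$, its zero set is a normal cobordism $N_0\to Q\times[0,1]$ from $\pi$ to the identity. Over $Y$, its zero set is a compact oriented manifold whose boundary is the union of $N$, $-Y$ and $m$ equally oriented copies of $N_0$. Novikov additivity gives
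\[ \sign N-\sign Y\pm m\sign N_0=0 . \]
Hence $\sign N_0=0$.

Since $Q$ is simply connected, the surgery obstruction of $N_0$ is $\frac18\sign N_0=0$. So $N_0$ can be surgered to an $h$-cobordism, and $\pi$ is homotopic to a diffeomorphism.
\end{proof}

\section{Exceptional primes give essential Gauss maps}\label{sec:sharp}

The construction in this section adapts that of \cite{OAI} to twisted generating functions. The rescaling in the following lemma and the function \eqref{eq:legendre} are both taken from there.

\begin{lem}\label{lem:embed}
Let $B$ and $M$ be closed manifolds, with $B$ connected. Let $\varLambda\subset J^1(B\times M)$ be a closed Legendrian whose projection to $B\times J^1M$ is an embedding. Suppose that $\varLambda$ is the $1$-jet of a function over $B_1\times M$, for some nonempty open $B_1\subset B$. Then $\varLambda$ is isotopic to a Legendrian whose projection to $T^*(B\times M)$ is an embedding.
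\end{lem}
\begin{proof}
Write points of $\varLambda$ as $(b,v,p_B,p_M,z)$. By hypothesis and compactness, there is a constant $\mu$ such that $|p_B-p_B'|\leq\mu|z-z'|$ for any two points with the same $(b,v,p_M)$. Choose a Morse function $h$ on $B$ with all its critical points in $B_1$, and scale it so that $|dh|>\mu$ outside $B_1$.

Multiplication of functions by $e^{th}$, for $t\in[0,1]$, is a contact isotopy. It takes our point to
\[ \big(b,\;v,\;e^h(p_B+z\,dh),\;e^hp_M,\;e^hz\big). \]
Two points with the same image in $T^*(B\times M)$ have the same $(b,v,p_M)$, and $p_B-p_B'=-(z-z')\,dh$. If $b\in B_1$ they coincide, because $\varLambda$ is a graph there. Otherwise $|dh|>\mu$ forces $z=z'$, and again they coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $p$ be exceptional, and choose $i$ such that $\varepsilon_i$ is trivial. The maps $G/O\to BO$ and $\sH\to T$ are $p$-local isomorphisms on $\pi_{2i}$. So by Proposition~\ref{prop:cyclotomic}, the rigid tube map takes a generator $e$ of $\pi_{2i}BO\cong\IZ$ to $pe'$ for some $e'\in\pi_{2i}T$.

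Let $K=S^{2i}\cup_pD^{2i+1}$ be the Moore space. For $l$ large, we get a family of tube functions on $\IR^l$ over the complement of the center of the top cell. It represents $e'$ on $S^{2i}$. Near the center it takes values in $\sQ$, and represents $e$ on a linking sphere.

Let $B$ be the double of a regular neighborhood of $K$ in a Euclidean space. It is a closed manifold that retracts onto $K$. Pull the family back and smooth it. We obtain an open cover $B=B_1\cup B_2$, where $B_1$ is the preimage of a small disk around the center, and a family $g_b$ over $B_2$ that is smooth away from $0\in\IR^l$. Near the closure of $B_1\cap B_2$ we have $g_b=\frac12\langle o_bw,w\rangle\in\sQ$.

Over $B_2\times S^{l-1}$ consider
\begin{equation}\label{eq:legendre}
f_2(b,v,w)=g_b(w)-\langle v,w\rangle,\qquad w\in\IR^l\smallsetminus0 .
\end{equation}
The fiberwise critical equation is $\nabla g_b(w)=v$. It is cut out transversely, since varying $v$ gives $v^\perp$ and scaling $w$ gives $v$. By Euler's identity $\langle v,w\rangle=2g_b(w)$ at a solution. Hence the corresponding point of $J^1S^{l-1}$ has $z=-g_b(w)$ and $p_M=-w-2zv$. So $w$ is a smooth function of $(v,p_M,z)$, and the critical locus embeds in $B_2\times J^1S^{l-1}$.

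Over $B_1\cap B_2$ we have $f_2=-g_b(v)+g_b(w-o_bv)$. Extend $-g_b(v)$ to a smooth function $f_1$ on $B_1\times S^{l-1}$. After a translation in $w$, the functions $f_1$ and $f_2$ form a twisted generating function with cocycle $q_{12}=g_b$. It generates a closed Legendrian satisfying the hypotheses of Lemma~\ref{lem:embed}. We obtain a nearby Lagrangian $L\subset T^*(B\times S^{l-1})$.

Legendrian isotopy preserves the homotopy class of the stable Gauss map. By Theorem~\ref{thm:gf}(ii), that of $L$ is therefore the composition
\[ L\overset{\pi}{\longrightarrow}B\times S^{l-1}\longrightarrow K\longrightarrow S^{2i+1}\overset{\pm e}{\longrightarrow}U/O . \]
The map $K\to U/O$ has order $p$, because $e$ generates $\pi_{2i+1}(U/O)\cong\IZ$. The map $L\to K$ has a homotopy section, because $\pi$ is a homotopy equivalence. So the stable Gauss map is essential at $p$.

This proves that (ii) implies (iii). Theorem~\ref{thm:main} shows that (iii) implies (i), and Theorem~\ref{thm:gf}(ii) shows that (i) implies (ii).
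\end{proof}

\begin{thebibliography}{AACK25}

\bibitem[AACK25]{AACK} M.~Abouzaid, D.~\'Alvarez-Gavela, S.~Courte and T.~Kragh, \emph{Normal invariant of nearby Lagrangians via twisted derivative}, arXiv:2505.12515.

\bibitem[Abo12a]{Abo1} M.~Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov class are homotopy equivalent}, Invent. Math. 189 (2012).

\bibitem[Abo12b]{Abo2} M.~Abouzaid, \emph{Framed bordism and Lagrangian embeddings of exotic spheres}, Ann. of Math. 175 (2012).

\bibitem[ACGK25]{ACGK} M.~Abouzaid, S.~Courte, S.~Guillermou and T.~Kragh, \emph{Twisted generating functions and the nearby Lagrangian conjecture}, Duke Math. J. 174 (2025).

\bibitem[ADP24]{ADP} J.~Asplund, Y.~Deshmukh and A.~Pieloch, \emph{Spectral equivalence of nearby Lagrangians}, arXiv:2411.08841.

\bibitem[AG26]{AG} D.~\'Alvarez-Gavela, \emph{Framed bordism of Lagrangian homotopy spheres via generating functions}, arXiv:2606.02409.

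\bibitem[AIS26]{AIS} D.~\'Alvarez-Gavela, K.~Igusa and M.~Sullivan, \emph{Legendrian and Lagrangian higher torsion}, arXiv:2603.28007.

\bibitem[AK18]{AK} M.~Abouzaid and T.~Kragh, \emph{Simple homotopy equivalence of nearby Lagrangians}, Acta Math. 220 (2018).

\bibitem[BHM93]{BHM} M.~B\"okstedt, W.~C. Hsiang and I.~Madsen, \emph{The cyclotomic trace and algebraic $K$-theory of spaces}, Invent. Math. 111 (1993).

\bibitem[BM20]{BM} A.~J. Blumberg and M.~A. Mandell, \emph{The eigensplitting of the fiber of the cyclotomic trace for the sphere spectrum}, arXiv:2012.07951.

\bibitem[B\"ok84]{Bok} M.~B\"okstedt, \emph{The rational homotopy type of $\Omega\mathrm{Wh}^{\mathrm{Diff}}(*)$}, Lecture Notes in Math. 1051, Springer, 1984.

\bibitem[BST15]{BST} F.~Bourgeois, J.~M. Sabloff and L.~Traynor, \emph{Lagrangian cobordisms via generating families: construction and geography}, Algebr. Geom. Topol. 15 (2015).

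\bibitem[BW87]{BW} M.~B\"okstedt and F.~Waldhausen, \emph{The map $BSG\to A(*)\to QS^0$}, Ann. of Math. Stud. 113, Princeton, 1987.

\bibitem[Car84]{Car} G.~Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. 120 (1984).

\bibitem[DM98]{DM} W.~G. Dwyer and S.~A. Mitchell, \emph{On the $K$-theory spectrum of a ring of algebraic integers}, $K$-Theory 14 (1998).

\bibitem[EKS16]{EKS} T.~Ekholm, T.~Kragh and I.~Smith, \emph{Lagrangian exotic spheres}, J. Topol. Anal. 8 (2016).

\bibitem[GH99]{GH} T.~Geisser and L.~Hesselholt, \emph{Topological cyclic homology of schemes}, Proc. Sympos. Pure Math. 67, AMS, 1999.

\bibitem[HHO17]{HHO} W.~Hart, D.~Harvey and W.~Ong, \emph{Irregular primes to two billion}, Math. Comp. 86 (2017).

\bibitem[HS78]{HS} L.~Hodgkin and V.~Snaith, \emph{The $K$-theory of some more well-known spaces}, Illinois J. Math. 22 (1978).

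\bibitem[Jin20]{Jin} X.~Jin, \emph{Microlocal sheaf categories and the $J$-homomorphism}, arXiv:2004.14270.

\bibitem[Kra13]{Kra1} T.~Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian conjecture}, Geom. Topol. 17 (2013).

\bibitem[Kra18]{Kra2} T.~Kragh, \emph{Generating functions in $\mathbb{R}^{2n}$ and the Hatcher--Waldhausen map}, arXiv:1804.02557.

\bibitem[Kur92]{Kur} M.~Kurihara, \emph{Some remarks on conjectures about cyclotomic fields and $K$-groups of $\mathbb{Z}$}, Compositio Math. 81 (1992).

\bibitem[May77]{May} J.~P. May, \emph{$E_\infty$ ring spaces and $E_\infty$ ring spectra}, Lecture Notes in Math. 577, Springer, 1977.

\bibitem[Mil66]{Mil} J.~Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. 72 (1966).

\bibitem[MM79]{MM} I.~Madsen and R.~J. Milgram, \emph{The classifying spaces for surgery and cobordism of manifolds}, Ann. of Math. Stud. 92, Princeton, 1979.

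\bibitem[MSZ89]{MSZ} J.~P. May, V.~P. Snaith and P.~Zelewski, \emph{A further generalization of the Segal conjecture}, Quart. J. Math. Oxford 40 (1989).

\bibitem[Oli88]{Oli} R.~Oliver, \emph{Whitehead groups of finite groups}, Cambridge Univ. Press, 1988.

\bibitem[Ope26]{OAI} OpenAI, \emph{A counterexample to the nearby Lagrangian conjecture}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[PS25]{PS} N.~Porcelli and I.~Smith, \emph{Bordism from quasi-isomorphism}, arXiv:2509.21587.

\bibitem[Rez06]{Rez} C.~Rezk, \emph{The units of a ring spectrum and a logarithmic cohomology operation}, J. Amer. Math. Soc. 19 (2006).

\bibitem[Rog02]{Rog} J.~Rognes, \emph{Two-primary algebraic $K$-theory of pointed spaces}, Topology 41 (2002).

\bibitem[Sou87]{Sou} C.~Soul\'e, \emph{\'El\'ements cyclotomiques en $K$-th\'eorie}, Ast\'erisque 147--148 (1987).

\bibitem[Wal82]{Wald} F.~Waldhausen, \emph{Algebraic $K$-theory of spaces, a manifold approach}, CMS Conf. Proc. 2, Part 1, AMS, 1982.

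\bibitem[Wal99]{Wall} C.~T.~C. Wall, \emph{Surgery on compact manifolds}, 2nd ed., AMS, 1999.

\bibitem[Was97]{Was} L.~C. Washington, \emph{Introduction to cyclotomic fields}, 2nd ed., Springer, 1997.

\bibitem[Wei13]{Wei} C.~A. Weibel, \emph{The $K$-book}, AMS, 2013.

\end{thebibliography}

\end{document}
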